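\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\git}{/\!\!/}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Fractional vortices and circle actions]{Fractional $U(1)$-vortices and Gromov--Witten invariants of circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
For an arbitrary ${\mb C}^*$-action on a smooth projective variety $X$, we give a closed formula for the contribution of the non-isolated orbits to virtual localization. The formula involves only classical equivariant cohomology. We deduce that the Gromov--Witten invariants of $X$ and of its free quotients $X\git{\mb C}^*$ are determined, in all genera, by those of the fixed locus and the topology of the action. If the fixed points are isolated, then the equivariant Gromov--Witten theory of $X$ and its equivariant $K$-ring, with the class of the tangent bundle, determine each other.
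\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Gromov--Witten theory of a smooth projective variety $X$ with an action of $T={\mb C}^*$, and of its quotients $X\git T$. The quantum Kirwan map relates the two theories by counting $U(1)$-vortices (\cite{GS}, \cite{Zil}, \cite{Woo}). For the target ${\mb C}^N$, Xu \cite{Xu} listed all affine vortices and computed this map, and the answer involves only the weights of the action. We ask how general this is. Once the fixed locus is known, do the curve counts on $X$ and on its quotients depend on anything besides the topology of the action? We prove that they do not.

This has been known when $X$ is a GKM manifold, that is, when a torus acts with finitely many fixed points and finitely many one-dimensional orbits. Virtual localization \cite{GP} then expresses all invariants through the GKM graph (\cite{LS}, \cite{Hir}, \cite{HM}), and the recent works \cite{Iri26}, \cite{Mil} are also set in this class. The hypothesis excludes every circle action in dimension at least two. It also fails for most spherical varieties and for Hilbert schemes of points on toric surfaces, although their fixed points are isolated. Without it, each edge of a localization graph carries a virtual integral over a moduli space of chains of orbits, which may be singular and of large dimension. These spaces appear in \cite{OP}. Musta\c{t}\u{a} and Musta\c{t}\u{a} \cite{MM} studied them through the Bia{\l}ynicki-Birula strata and a network of stacky quotients. Fan and Lee \cite{FL} obtained a recursion whose coefficients are such integrals, and compared them for projective bundles over GKM manifolds. Other results that determine Gromov--Witten invariants from topological data concern special constructions, such as projective bundles \cite{Fan} and weighted blow-ups \cite{CDW}.

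We evaluate all of the edge integrals. For each rational number $r=a/b\neq0$ we build a unipotent matrix $M_r(s)$ from the tangent weights and the equivariant cohomology of the $\mu_b$-fixed locus of $X$. Theorem \ref{thm:edge} says that the generating function of the integrals over chains of weight $1/r$ is
\begin{align*}
\frac{M_r(u)\,M_r(-v)^{-1}-1}{u+v}.
\end{align*}
This has three consequences.
\begin{enumerate}
\item In all genera, the invariants of $X$ are determined by those of the fixed locus, its normal bundle, and the image of the equivariant $K$-theory of $X$ in that of the fixed locus (Theorem \ref{thm:general}).
\item If the fixed points are isolated, the equivariant Gromov--Witten theory carries exactly the same information as the pair $(K_T(X),[TX])$ (Theorem \ref{thm:isolated}). In particular it is preserved by equivariant homotopy equivalences that take an ample class to an ample class.
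\item The data in (1) and the linearization determine the invariants of every free quotient $X\git T$, again in all genera (Theorem \ref{thm:quotient}).
\end{enumerate}

The proof of the formula has three steps. First, Morse theory shows that the equivariant cohomology of the $\mu_b$-fixed locus defines a lattice of Laurent series, each member of which is determined by its regular part. Second, we consider vortices of fractional vortex number on a sphere with one orbifold point. Their fixed loci contain the chains of weight $1/r$, and their value at the orbifold point is a $\mu_b$-fixed point. Third, we localize with respect to a single resonant subtorus. This places the edge integrals in the lattice, and so computes them.

Several of the ideas have earlier sources. For integral $r$ our auxiliary space is the Seidel space that defines shift operators (\cite{Sei}, \cite{OP}, \cite{Iri17}). Localization at a resonance was used by Aganagic and Okounkov \cite[\S6.4]{AO} to cancel the poles of vertex functions. Milanov \cite{Mil} proved a related cancellation by the Gamma class for GKM manifolds. For quotients we use symplectic cuts \cite{Ler} and the absence of negative powers of the equivariant parameter, in the spirit of \cite{FL2} and \cite{Iri23}. We do not treat orbifold or non-abelian quotients. We also determine the invariants of $X\git T$ without computing the quantum Kirwan map itself; see \cite{Gon} for its relation to shift operators.

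\subsection*{Organization}

Sections \ref{sec:top} and \ref{sec:loc} set up the two sides of the formula: the first constructs the matrices $M_r$, and the second recalls virtual localization and defines the edge integrals. Section \ref{sec:edge} proves the formula and works out an example. We apply it to $X$ in Section \ref{sec:recon} and to the quotients of $X$ in Section \ref{sec:quot}.

\section{Topology of circle actions}\label{sec:top}

\subsection{Notation and Morse theory}

Let $X$ be a smooth projective $T$-variety with a linearized ample line bundle $L$. Homology, cohomology and $K$-theory have rational coefficients, and curve classes lie in $H_2(X;{\mb Q})$. Euler classes are equivariant. We write
\begin{align*}
H_T^*({\rm pt})={\mb Q}[\lambda],\qquad R={\mb Q}[\lambda,\lambda^{-1}],\qquad V=H^*(X^T)\otimes R.
\end{align*}
The normal bundle of $X^T$ splits into weight spaces, $N=\bigoplus_{w\neq0}N_w$.

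For a fixed component $F$, define $m_F\in H_2^T(X)$ by letting $\langle D,m_F\rangle$ be the coefficient of $\lambda$ in $D|_F$, for $D\in H^2_T(X)$. The differences $m_F-m_{F'}$ lie in $H_2(X)$. The {\it height} of $F$ is $h(F)=-\langle c_1^T(L),m_F\rangle$. It is the value on $F$ of a moment map $h$, which increases in the directions of positive weight.

For a smooth closed invariant subvariety $Z\subset X$, the ${\mb Q}[\lambda]$-module $H_T^*(Z)$ is free and injects into $H_T^*(Z^T)$. We also need the following standard consequence of the equivariant perfection of $h$.

\begin{lemma}[\cite{Kir}, \cite{TW}]\label{lem:morse}
Let $F$ be a component of $Z^T$, and let $N^+$ be the positive part of its normal bundle in $Z$. The restrictions to $F$ of the classes in $H_T^*(Z)$ that vanish on all higher fixed components form the ideal generated by $e(N^+)$. Each element of this ideal is the restriction of such a class that also vanishes on the other components of height $h(F)$. The same holds for lower components and the negative part of the normal bundle.
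\end{lemma}

\subsection{Isotropy data}

For $b\geq1$ let $Z_b\subset X$ be the fixed locus of the group $\mu_b$ of $b$-th roots of unity. It is smooth, and the normal bundle of $X^T$ in $Z_b$ is $N^b=\bigoplus_{b|w}N_w$. Let
\begin{align*}
{\mc H}_b\subset H^*(X^T)[\lambda]
\end{align*}
be the image of $H_T^*(Z_b)$. For large $b$ we have $Z_b=X^T$, so only finitely many of these subrings are proper.

\begin{defn}
A {\bf matching} between $X$ and another smooth projective $T$-variety $X'$ is a graded ring isomorphism $\varphi:H^*(X^T)\to H^*(X'^T)$ which preserves the integral and the Chern classes of $T(X^T)$ and of each $N_w$, and whose ${\mb Q}[\lambda]$-linear extension takes ${\mc H}_b$ onto ${\mc H}'_b$ for all $b$.
\end{defn}

A matching identifies the fixed components, the rings $H_T^*(X)$ and $H_T^*(X')$, the groups $H_2(X)$ and $H_2(X')$, and the classes $m_F$.

The rings ${\mc H}_b$ can be packaged into one. Let $K_T(X)$ be the topological $S^1$-equivariant $K$-theory, an algebra over $K_T({\rm pt})={\mb Q}[y,y^{-1}]$. Restriction and the Chern character embed it as a subring ${\mc K}\subset H^*(X^T)[y,y^{-1}]$.

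\begin{lemma}\label{lem:K}
A graded ring isomorphism $H^*(X^T)\to H^*(X'^T)$ takes ${\mc K}$ onto ${\mc K}'$ if and only if it takes ${\mc H}_b$ onto ${\mc H}_b'$ for all $b$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $b$-th root of unity, and put $y=\zeta e^\lambda$. By Segal's localization theorem and the Atiyah--Segal completion theorem (see \cite{Ros}), the completion of ${\mc K}\otimes{\mb C}$ at $\zeta$ is the closure of ${\mc H}_b\otimes{\mb C}$ in $H^*(X^T;{\mb C})[[\lambda]]$. At the other points of ${\mb C}^*$ the completion of ${\mc K}\otimes{\mb C}$ is that of the ambient module. A submodule of a finitely generated ${\mb C}[y,y^{-1}]$-module is determined by its completions, and the graded submodule ${\mc H}_b$ is determined by its closure.
\end{proof}

\subsection{The lattices $\Lambda_r$ and the matrices $M_r$}

Fix $r=a/b\neq0$ in lowest terms, with $b>0$. Let $s$ be a formal variable and put
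\begin{align*}
z=s-\lambda/r,\qquad\text{so that}\qquad\lambda+rz=rs.
\end{align*}
For a Laurent series $f$ in $s$, we write $[f]_+$ for the regular part and $[f]_-$ for the principal part. For $\alpha\in H^*(X^T)[\lambda]$, we write $\alpha^{(r)}$ for the result of substituting $rs$ for $\lambda$. Define
\begin{align}\label{eq:g}
g_r=\prod_w\prod_x\frac{\prod_{k\leq wr}(x+w\lambda+kz)}{\prod_{k\leq0}(x+w\lambda+kz)},
\end{align}
where $k$ runs over integers and $x$ over the ordinary Chern roots of $N_w$. All but finitely many factors cancel. A factor $x+w\lambda+kz$ is a unit of $V[[s]]$ unless $k=wr$, in which case it is $x+wrs$. This exceptional factor occurs only in the numerator, and it occurs exactly when $wr$ is a positive integer. Hence
\begin{align}\label{eq:gunit}
g_r=(\text{a unit of }V[[s]])\cdot e\Big(\bigoplus_{b|w,\ wr>0}N_w\Big)^{(r)},
\end{align}
and $g_r$ is invertible in $V((s))$.

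\begin{defn}
The lattice $\Lambda_r\subset V((s))$ is the $R[[s]]$-span of $\{g_r^{-1}\alpha^{(r)}\ |\ \alpha\in{\mc H}_b\}$.
\end{defn}

\begin{lemma}\label{lem:lattice}
The map $[\,\cdot\,]_+:\Lambda_r\to V[[s]]$ is bijective. There is a unique $M_r(s)\in1+s^{-1}{\rm End}_R(V)[s^{-1}]$ with $M_rV\subset\Lambda_r$. It is unipotent, and $\Lambda_r=M_rV[[s]]$.
\end{lemma}

\begin{proof}
Assume $r>0$; for $r<0$ reverse the height. Let $\gamma$ run over homogeneous bases of the groups $H^*(F)$. By Lemma \ref{lem:morse} there is a class $\alpha_\gamma\in{\mc H}_b$ which restricts to $\gamma\,e(\bigoplus_{b|w,\,w>0}N_w)$ on $F$ and vanishes on the other components of height at least $h(F)$. The same lemma and descending induction on the height show that these classes span ${\mc H}_b$.

By (\ref{eq:gunit}), the operator $\gamma\mapsto g_r^{-1}\alpha_\gamma^{(r)}$ is block triangular, and its diagonal blocks are multiplications by units. Composing with the inverse of the diagonal, we get
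\begin{align*}
\Lambda_r=(1+n)V[[s]],
\end{align*}
where $n\in{\rm End}_R(V)((s))$ strictly lowers the height. The map $f\mapsto f+[nf]_+$ is unipotent on $V[[s]]$. This proves the first claim, and the uniqueness of $M_r$.

The finite sum $P=1-[n]_++[n[n]_+]_+-\cdots$ is regular and unipotent, and it satisfies $P=1-[nP]_+$. Therefore $M_r=(1+n)P=1+[nP]_-$ has the stated properties.
\end{proof}

The proof gives the finite formula
\begin{align}\label{eq:M}
M_r=1+[n]_--[n[n]_+]_-+[n[n[n]_+]_+]_--\cdots.
\end{align}
When the fixed points are isolated, there is one homogeneous class $\alpha_q$ for each fixed point $q$, and
\begin{align}\label{eq:n}
n_{pq}=\frac{g_r|_q}{g_r|_p}\cdot\frac{\alpha_q|_p}{\alpha_q|_q}\qquad(p\neq q),
\end{align}
where the second ratio is a rational number.

\section{Virtual localization}\label{sec:loc}

\subsection{Unbroken chains}

Suppose a torus acts on a smooth projective variety or orbifold, and hence on a moduli stack ${\mc M}$ of stable maps to it. For an open and closed substack ${\mc M}'$ of the fixed locus, put
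\begin{align*}
[{\mc M}']^{\rm loc}=\frac{[{\mc M}']^{\rm vir}}{e(N^{\rm vir})}.
\end{align*}
The virtual localization formula (\cite{GP}, \cite{CKL}) says that $[{\mc M}]^{\rm vir}$ is the push-forward of this class from the whole fixed locus.

We recall the structure of the fixed locus from \cite[\S2]{MM} and \cite[\S2]{FL}. A finite cover of the torus acts on the domain of a fixed map, so each branch at a special point has a rational tangent weight. Call a node {\it breaking} if its two weights do not add up to zero. The smoothing parameter of such a node has nonzero weight, so the node persists in every family of fixed maps. The weights at the markings and at the breaking nodes are locally constant in such families.

Cutting at a breaking node expresses a part of the fixed locus, up to the choice of the node, as a fibre product of two fixed loci ${\mc M}_1$ and ${\mc M}_2$ over the fixed locus of the target. By the normalization sequence its localized class is
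\begin{align}\label{eq:glue}
\frac{e(\nu)}{-\psi'-\psi''}\cap\Delta^!\big([{\mc M}_1]^{\rm loc}\times[{\mc M}_2]^{\rm loc}\big).
\end{align}
Here $\Delta$ and $\nu$ are the diagonal and the normal bundle of the fixed locus of the target, and $\psi',\psi''$ are the equivariant cotangent classes at the node. The same rule holds for a non-separating node.

\begin{defn}
An {\bf unbroken chain} is a fixed stable map whose domain is a chain of rational curves with a marking at each end, such that the torus acts nontrivially on every component and no node is breaking. An {\bf $r$-chain} in $X$ is an unbroken chain whose markings $x_+,x_-$ have tangent weights $\lambda/r$ and $-\lambda/r$.
\end{defn}

The $r$-chains form an open and closed substack ${\mc E}_r\subset\coprod_\beta\ov{\mc M}_{0,2}(X,\beta)^T$, with evaluation maps $ev_\pm$ to $X^T$. Localization on the domain shows that a chain with $x_\pm$ in $F_\pm$ has class
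\begin{align}\label{eq:class}
r(m_{F_+}-m_{F_-}).
\end{align}
Only finitely many classes occur, so ${\mc E}_r$ is proper. The classes $\bar\psi_\pm=\psi_\pm\pm\lambda/r$ are the non-equivariant cotangent classes, and they are nilpotent. The {\it edge kernel} $E_r(u,v)\in(uv)^{-1}{\rm End}_R(V)[u^{-1},v^{-1}]$ is defined by
\begin{align*}
E_r(u,v)\gamma=e(N)\cdot ev_{+*}\left(\frac{ev_-^*\gamma}{(u-\bar\psi_+)(v-\bar\psi_-)}\cap[{\mc E}_r]^{\rm loc}\right).
\end{align*}

\subsection{The graph sum}

Cut a fixed stable map to $X$ at all of its breaking nodes. On each connected piece the action is either trivial on every component or nontrivial on every component. A piece of the first kind is a stable map to $X^T$, and its localized class is
\begin{align}\label{eq:vertex}
[\ov{\mc M}_{g,n}(X^T,\beta)]^{\rm vir}\big/e(R\pi_*f^*N).
\end{align}
A piece of the second kind cannot be a cycle, because the height is monotone along it. It is therefore an $r$-chain for some $r$, possibly with unmarked ends. An unmarked end multiplies $[{\mc E}_r]^{\rm loc}$ by the tangent class $-\psi_\pm$.

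Rule (\ref{eq:glue}) now writes each invariant of $X$ as a finite sum over graphs. Every factor attached to the end of a chain is a power series in $\bar\psi_\pm$, so the integrals over ${\mc E}_r$ are combinations of coefficients of $E_r$. The integrals against (\ref{eq:vertex}) are called {\it twisted invariants}. By the theorem of Coates and Givental \cite{CG}, they are universal expressions in the Chern classes of the $N_w$ and the descendant invariants of $X^T$ of no larger genus and degree. We record the conclusion.

\begin{prop}\label{prop:graph}
The equivariant descendant invariants of $X$ in genus $g$ and class $\beta$ are given by a universal graph sum in the following data:
\begin{enumerate}
\item the ring $H^*(X^T)$ with its integral, the Chern classes of the $N_w$, the classes $m_F$, and the restrictions of the insertions to $X^T$;
\item the descendant invariants of $X^T$ of genus at most $g$ and degree at most $L\cdot\beta$;
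\item the edge kernels $E_r$.
\end{enumerate}
\end{prop}

\section{Fractional vortices and the edge formula}\label{sec:edge}

\begin{thm}\label{thm:edge}
For every smooth projective $T$-variety and every rational number $r\neq0$,
\begin{align}\label{eq:edge}
E_r(u,v)=\frac{M_r(u)\,M_r(-v)^{-1}-1}{u+v}.
\end{align}
\end{thm}

It is convenient to encode $E_r$ in an $R$-linear operator $A_r:V[[s]]\to s^{-1}V[s^{-1}]$, namely
\begin{align}\label{eq:A}
A_rf=e(N)\cdot ev_{+*}\left(\frac{ev_-^*f(-\bar\psi_-)}{s-\bar\psi_+}\cap[{\mc E}_r]^{\rm loc}\right)=-\mathop{\rm Res}_{t=0}E_r(s,-t)f(t)\,dt.
\end{align}
The geometric content of the theorem is the following statement.

\begin{prop}\label{prop:key}
For every $f\in V[[s]]$ we have $f+A_rf\in\Lambda_r$.
\end{prop}

\subsection{Vortices on the teardrop}

Consider the orbifold
\begin{align*}
{\mc X}=\big[\big(X\times({\mb C}^2\setminus0)\big)/{\mb C}^*\big],\qquad t\cdot(x,v_0,v_1)=(t^{-a}x,\ t^bv_0,\ tv_1).
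\end{align*}
It is an $X$-bundle over the weighted projective line ${\mb P}={\mb P}(b,1)$. The point $0=[0:1]$ is an ordinary point, and $\infty=[1:0]$ has isotropy group $\mu_b$. The bundle is associated with a line bundle of degree $-r$. Its sections are thus the holomorphic data of $U(1)$-vortices with target $X$ and vortex number $-r$. We will not need the vortex equation itself.

Let $\widehat T=T\times{\mb C}^*$ act by $(\tau,\rho)\cdot(x,v_0,v_1)=(\tau x,\rho v_0,v_1)$, with equivariant parameters $\lambda$ and $z$. The tangent line of ${\mb P}$ at $0$ has weight $z$. The fibre over $0$ is $X$, on which $\widehat T$ acts through $\tau$. The fibre over $\infty$ is $[X/\mu_b]$, on which $\widehat T$ acts through $\tau\rho^r$, that is, with parameter $\lambda+rz=rs$. Let
\begin{align*}
T_r=\{(t^a,t^{-b})\ |\ t\in{\mb C}^*\}\subset\widehat T
\end{align*}
be the subtorus on which $s$ vanishes. It acts nontrivially on ${\mb P}$, and trivially on the coarse fibre over $\infty$. Its fixed locus in the fibre over $0$ is $X^T$.

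Let ${\mc M}$ be the moduli stack of genus zero twisted stable maps to ${\mc X}$ \cite{AGV} which have degree one over ${\mb P}$, an ordinary marking $x_1$, and a marking $x_\infty$ with isotropy $\mu_b$. Let ${\mc U}\subset{\mc M}^{T_r}$ consist of the maps whose coarse map is an unbroken chain for $T_r$, with $x_1$ over $0$ and $x_\infty$ over $\infty$. By Section \ref{sec:loc}, ${\mc U}$ is open and closed in ${\mc M}^{T_r}$.

\begin{lemma}\label{lem:U}
A point of ${\mc U}$ is either a section of ${\mc X}$, or a section with an $r$-chain in the fibre over $0$ attached by its end $x_+$. Evaluation gives $\widehat T$-equivariant maps $ev_1:{\mc U}\to X^T$ and $ev_\infty:{\mc U}\to Z_b$. The stack ${\mc U}$ is proper, and ${\mc U}^{\widehat T}=X^T\sqcup{\mc E}_r$.
\end{lemma}

\begin{proof}
Exactly one component dominates ${\mb P}$, and the others lie over $0$ or $\infty$. None lies over $\infty$, since $T_r$ would act trivially on it. So the dominating component carries $x_\infty$ and is a section. Its value at $\infty$ is a point of $X$ fixed by $\mu_b$, because $a$ is prime to $b$.

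The remaining components, if any, form an unbroken chain in $X$. If its tangent weight at the node is $c\lambda$, then $c\lambda+z$ vanishes on $T_r$, so $c=1/r$. In either case $x_1$ maps to a $T_r$-fixed point over $0$.

Such a map is $\widehat T$-fixed exactly when the section is the constant section through a point of $X^T$. This describes ${\mc U}^{\widehat T}$. Each connected component of ${\mc U}$ is proper and so contains a fixed point. Hence there are finitely many of them.
\end{proof}

\begin{lemma}\label{lem:section}
The localized class of the locus $X^T\subset{\mc M}^{\widehat T}$ of constant sections is
\begin{align*}
\frac{1}{c}\cdot\frac{g_r}{e(N^b)^{(r)}}\cap[X^T],
\end{align*}
where $c=z$ if $b>1$ and $c=-z^2$ if $b=1$.
\end{lemma}

\begin{proof}
The vertical tangent bundle along a constant section is $T(X^T)\oplus\bigoplus_wN_w\otimes{\mc O}(-aw)$. The first summand gives the fixed part of the obstruction theory, which is unobstructed.

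The monomials $v_0^{-k}v_1^{bk-aw}$ with both exponents nonnegative form a basis of $H^0({\mb P},{\mc O}(-aw))$. Those with both exponents negative form a basis of $H^1$. So a Chern root $x$ of $N_w$ contributes the roots $x+w\lambda+kz$, with $wr\leq k\leq0$ in $H^0$ and $0<k<wr$ in $H^1$. The resulting product is (\ref{eq:g}) with $k\leq wr$ replaced by $k<wr$. This is $g_r/e(N^b)^{(r)}$.

The rest of the virtual normal bundle comes from moving $x_1$ along ${\mb P}$, which has weight $z$. If $b=1$ one can also move $x_\infty$, which has weight $-z$.
\end{proof}

\subsection{Localization at the resonance}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For large $j$, the submodule $s^jV[[s]]$ is contained in $\Lambda_r$ and killed by $A_r$. So we may assume $f=\gamma s^j$ with $\gamma\in H^*(X^T)$.

Let ${\mc O}$ be the ring obtained from ${\mb Q}[\lambda,z]$ by inverting the linear forms that are not multiples of $s$. These forms are units in $R[[s]]$, so ${\mc O}\subset R[[s]]$. We restrict ${\mc M}$ to the finitely many classes that occur in ${\mc U}$. No point outside ${\mc M}^{T_r}$ has a stabilizer containing $T_r$. By the localization theorem \cite{AB}, the push-forward
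\begin{align*}
H_*^{\widehat T}({\mc M}^{T_r})\otimes{\mc O}\longrightarrow H_*^{\widehat T}({\mc M})\otimes{\mc O}
\end{align*}
is an isomorphism. Let $\omega$ be the component on ${\mc U}$ of the preimage of $[{\mc M}]^{\rm vir}$, and put
\begin{align*}
\alpha=ev_{\infty*}\big(ev_1^*\gamma\cdot(\lambda/r-\psi_1)^j\cap\omega\big)\in H^*_{\widehat T}(Z_b)\otimes{\mc O}.
\end{align*}
Since $\widehat T$ acts on $Z_b$ with parameter $rs$, and $s$ has not been inverted, $\alpha|_{X^T}$ lies in the $R[[s]]$-span of ${\mc H}_b^{(r)}$. In other words, $g_r^{-1}\alpha|_{X^T}\in\Lambda_r$.

Now we invert $s$ in order to compute $\alpha|_{X^T}$. The push-forward above remains injective, so virtual localization for $\widehat T$ shows that $\omega$ is the push-forward of $[X^T\sqcup{\mc E}_r]^{\rm loc}$. On both parts $ev_\infty$ lands in $X^T$. Pushing forward from $X^T$ to $Z_b$ and restricting back multiplies by $e(N^b)^{(r)}$, which cancels the denominator in Lemma \ref{lem:section}.

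On the constant sections $\psi_1=-z$, so $\lambda/r-\psi_1=s$. They contribute $c^{-1}g_rf$.

On ${\mc E}_r$ we have $x_1=x_-$, so $\lambda/r-\psi_1=-\bar\psi_-$. The node joining the chain to the section is breaking for $\widehat T$, and we apply (\ref{eq:glue}). The fibre over $0$ has trivial normal bundle of weight $z$. Hence the localized class of the chains, as maps to ${\mc X}$, is $z^{-1}[{\mc E}_r]^{\rm loc}$, and the factor at the node is
\begin{align*}
\frac{z\,e(N)}{z-\psi_+}=\frac{z\,e(N)}{s-\bar\psi_+}.
\end{align*}
Together with Lemma \ref{lem:section}, this gives the contribution $c^{-1}g_rA_rf$.

Therefore $g_r^{-1}\alpha|_{X^T}=c^{-1}(f+A_rf)$. Since $c$ is a unit of $R[[s]]$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Both $M_r$ and $M_r^{-1}$ are polynomials in $s^{-1}$ with constant term $1$. For $f\in V[[s]]$, the element
\begin{align*}
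M_r[M_r^{-1}f]_+=f-M_r[M_r^{-1}f]_-
\end{align*}
lies in $\Lambda_r$ and has regular part $f$. By Lemma \ref{lem:lattice} and Proposition \ref{prop:key},
\begin{align}\label{eq:AM}
f+A_rf=M_r[M_r^{-1}f]_+.
\end{align}
For any Laurent series $\phi$ we have $[\phi]_-(s)={\rm Res}_{t=0}\,\phi(t)\,dt/(s-t)$, where $1/(s-t)$ is expanded in powers of $t$. Hence
\begin{align*}
A_rf=-\mathop{\rm Res}_{t=0}\frac{M_r(s)M_r(t)^{-1}-1}{s-t}f(t)\,dt.
\end{align*}
The numerator is a polynomial in $s^{-1},t^{-1}$ that vanishes for $s=t$. So the kernel lies in $(st)^{-1}{\rm End}_R(V)[s^{-1},t^{-1}]$, and it is determined by these residues. Comparing with (\ref{eq:A}) gives (\ref{eq:edge}).
\end{proof}

\begin{example}
Let $T$ act on ${\mb P}^2$ by $[\xi_0:t\xi_1:t^2\xi_2]$, with fixed points $p_0,p_1,p_2$. Take $r=1$ and set $\lambda=1$. The $1$-chains from $p_0$ to $p_2$ form the pencil of conics spanned by $\xi_0\xi_2$ and $\xi_1^2$. The values of $g_1$ at the fixed points are $2s^2(1+s)$, $-s$ and $-1/(2+2s)$. We may take for $\alpha_{p_1}$ the class of the line $p_0p_1$, and $\alpha_{p_2}=1$. Then (\ref{eq:n}) gives
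\begin{align*}
n_{01}=\frac{-1}{s(1+s)},\qquad n_{12}=\frac{1}{2s(1+s)},\qquad n_{02}=\frac{-1}{4s^2(1+s)^2}.
\end{align*}
By (\ref{eq:M}), the entries of $M_1$ above the diagonal are $-1/s$, $1/(2s)$ and $-1/(4s^2)$, in the same order. By (\ref{eq:AM}), the last one is the integral of $e(T_{p_0}{\mb P}^2)/(s-\bar\psi_+)$ over the pencil.

This can be checked with the two-dimensional torus. Perturb the weights at $p_0$ to $(1,2+2\eta)$. The double line and the broken conic then contribute
\begin{align*}
\frac{1}{4\eta(1+\eta)^3(1+2\eta)(s+\eta)}-\frac{1}{4\eta(1+\eta)(1+2\eta)^2s},
\end{align*}
which tends to $-1/(4s^2)$ as $\eta\to0$.
\end{example}

\section{Reconstruction of Gromov--Witten invariants}\label{sec:recon}

\subsection{Arbitrary fixed loci}

\begin{thm}\label{thm:general}
Suppose that a matching between $X$ and $X'$ identifies the descendant invariants of $X^T$ and $X'^T$ in genus at most $g$. Then it identifies the equivariant descendant invariants of $X$ and $X'$ in genus at most $g$, and hence also the ordinary ones.
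\end{thm}

\begin{proof}
The matching identifies the lattices $\Lambda_r$. By Lemma \ref{lem:lattice} it identifies the matrices $M_r$, and by Theorem \ref{thm:edge} the edge kernels. Now apply Proposition \ref{prop:graph}.
\end{proof}

The theorem is effective: substituting (\ref{eq:M}) and (\ref{eq:edge}) into the graph sum gives a finite formula for each invariant.

\subsection{Isolated fixed points}

When $X^T$ is finite, the vertex terms are Hodge integrals, and nothing but topology remains. In this case there is also a converse.

\begin{thm}\label{thm:isolated}
Let $X$ and $X'$ be smooth projective $T$-varieties with finitely many fixed points. The following are equivalent.
\begin{enumerate}
\item There is an isomorphism of ${\mb Q}[y,y^{-1}]$-algebras $K_T(X)\to K_T(X')$ taking $[TX]$ to $[TX']$.
\item There is an isomorphism of graded ${\mb Q}[\lambda]$-algebras $H_T^*(X)\to H_T^*(X')$ that identifies the equivariant descendant invariants in all genera.
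\item There is an isomorphism of graded ${\mb Q}[\lambda]$-algebras $H_T^*(X)\to H_T^*(X')$ that identifies the small equivariant quantum products.
\end{enumerate}
\end{thm}

In (2) and (3), curve classes are identified by the dual of the induced map on $H^2$.

\begin{proof}
Over the fraction field of the coefficients, each of these algebras is a product of fields indexed by the fixed points. So each of the isomorphisms is induced by a bijection of fixed points. In case (1) this bijection preserves the weights, and it is a matching by Lemma \ref{lem:K}. Thus (1) implies (2) by Theorem \ref{thm:general}. Clearly (2) implies (3).

Assume (3). Consider the fundamental solution $S=1+\sum_{\beta\neq0}Q^\beta S_\beta$, where
\begin{align*}
S_\beta\alpha=ev_{1*}\Big(\frac{ev_2^*\alpha}{z-\psi_1}\cap[\ov{\mc M}_{0,2}(X,\beta)]^{\rm vir}\Big).
\end{align*}
We regard it as an operator on $V$, with coefficients rational in $z$. Write the quantum product as $\sum Q^\beta\star_\beta$. For $D\in H_T^2(X)$ the quantum differential equation \cite{Giv96} reads
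\begin{align*}
z(D\cdot\beta)S_\beta+[D,S_\beta]=\sum_{\beta'+\beta''=\beta,\ \beta''\neq0}S_{\beta'}\circ(D\,\star_{\beta''}).
\end{align*}
The left side determines $S_\beta$ whenever $D\cdot\beta\neq0$. Taking $D$ ample, we see that $S$ is supported on the monoid generated by the classes with $\star_\beta\neq0$, and is determined there by the quantum product. Hence $S=S'$.

Fix $r$ and expand $f=(S\alpha)|_{X^T}$ at $s=0$. In the graph sum for $f$, a fixed map contributes a principal part if its first marking is the end $x_+$ of an $r$-chain, because then $z-\psi_1=s-\bar\psi_+$. Every other fixed map contributes a regular series. Removing the $r$-chain from a map of the first type leaves either a map of the second type or just the insertion $\alpha$. By (\ref{eq:glue}), the factor at the node is obtained by evaluating $1/(z-\psi_1)$ at $s=-\bar\psi_-$. This gives the recursion of \cite{FL} in the form
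\begin{align*}
[f]_-=A_r^Q[f]_+.
\end{align*}
Here the superscript $Q$ means that the $(p,q)$ entry is multiplied by $Q^{r(m_p-m_q)}$, in accordance with (\ref{eq:class}). This operation is conjugation by a diagonal matrix. So (\ref{eq:AM}) yields
\begin{align*}
S=M_r^Q\,P,
\end{align*}
where $P$ is regular at $s=0$ and $P\equiv1$ modulo $Q$.

Any series congruent to $1$ modulo $Q$ has a unique factorization into a factor of the form $1+O(s^{-1})$ and such a regular factor. The factors are found by induction on the degree, and they are supported on the monoid above. Therefore $M_r=M_r'$, and $\Lambda_r=\Lambda_r'$ for all $r$.

Since $1\in{\mc H}_b$, formula (\ref{eq:gunit}) shows that the projection of $\Lambda_r$ to the coordinate $p$ is $s^{-d}R[[s]]$, where $d$ is the number of weights $w$ at $p$ such that $wr$ is a positive integer. Taking $r=\pm1/b$ for all $b$, we recover the weights at $p$ by inclusion and exclusion. Hence $g_r=g_r'$. It follows that ${\mc H}_b^{(r)}$ and ${\mc H}_b'^{(r)}$ have the same $R[[s]]$-span, so the graded modules ${\mc H}_b$ and ${\mc H}_b'$ are equal. Lemma \ref{lem:K} gives (1).
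\end{proof}

\begin{cor}\label{cor:homotopy}
Let $X$ and $X'$ have finitely many fixed points. Any ${\mb Q}[y,y^{-1}]$-algebra isomorphism $K_T(X)\to K_T(X')$ that takes the class of a linearized ample line bundle to another such class is induced by a matching. So is the map given by any $S^1$-equivariant homotopy equivalence that takes some ample class to an ample class. In both cases all Gromov--Witten invariants of $X$ and $X'$ agree.
\end{cor}

\begin{proof}
In both cases we obtain a bijection of fixed points that preserves the rings ${\mc H}_b$ and the ordering by height. By Lemma \ref{lem:morse}, the number of positive weights at $p$ divisible by $b$ is half the least degree of an element of ${\mc H}_b$ that is nonzero at $p$ and vanishes at all higher points. The negative weights are found in the same way. So the bijection preserves the weights, and Theorem \ref{thm:general} applies.
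\end{proof}

\begin{rem}
If a torus of higher rank acts with isolated fixed points, then so does its generic one-parameter subgroup. The equivariant invariants are polynomials on the Lie algebra, so they are determined by their restrictions to these subgroups. Hence Theorem \ref{thm:edge} computes them without any assumption on the one-dimensional orbits.
\end{rem}

\section{Circle quotients}\label{sec:quot}

Assume now that the semistable locus $X^{ss}$ of $L$ is nonempty and that $T$ acts freely on it. Let $Y=X\git T$, let $\kappa:H_T^*(X)\to H^*(Y)$ be the classical Kirwan map, and put $p=\kappa(\lambda)$.

\begin{thm}\label{thm:quotient}
Let $(X,L)$ and $(X',L')$ be as above, and let $\varphi$ be a matching that takes $c_1^T(L)$ to $c_1^T(L')$. Then $\varphi$ descends through the Kirwan maps to an isomorphism $H^*(Y)\to H^*(Y')$. If $\varphi$ identifies the descendant invariants of $X^T$ and $X'^T$ in genus at most $g$, then this isomorphism identifies the descendant invariants of $Y$ and $Y'$ in genus at most $g$.
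\end{thm}

By Corollary \ref{cor:homotopy}, if $X^T$ is finite then all Gromov--Witten invariants of $Y$ are determined by the pair $(K_T(X),[L])$. The rest of the section proves the theorem.

\subsection{Symplectic cuts}

Let $W_\pm=(X\times{\mb C})\git T$, for the action $t\cdot(x,\xi)=(tx,t^{\mp1}\xi)$ and the linearization $L$. These are smooth projective varieties, with a residual action of $T$ through the factor $X$. The fixed locus of $W_\pm$ consists of $Y$ and the fixed components $F\subset X$ with $\pm h(F)>0$. The normal bundles of the latter are the same as in $X$. The normal bundle of $Y$ is a line bundle with Euler class $\pm(\lambda-p)$.

The projection to $X$ induces a map $[W_\pm/T]\to[X/T]$. The pull-back $\tilde\alpha$ of $\alpha\in H_T^*(X)$ satisfies
\begin{align*}
\tilde\alpha|_Y=\kappa(\alpha),\qquad\tilde\alpha|_F=\alpha|_F.
\end{align*}
By Kirwan surjectivity for $X\times{\mb C}$, these classes span $H_T^*(W_\pm)$ over ${\mb Q}[\lambda]$. The map $H^*(W_\pm)\to H^*(Y)$ is surjective, so $H_2(Y)$ injects into $H_2(W_\pm)$. We measure degrees on $W_\pm$ and on $Y$ by the ample classes induced by $L$.

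\begin{lemma}\label{lem:cut}
The matching $\varphi$ induces an isomorphism $H^*(Y)\to H^*(Y')$, and matchings between $W_\pm$ and $W'_\pm$.
\end{lemma}

\begin{proof}
The map $\kappa$ is onto. Its kernel is the sum of the ideal of classes vanishing on all fixed components of positive height and the ideal of classes vanishing on all those of negative height \cite{TW}. This gives the isomorphism. It preserves $p$ and $c(TY)=\kappa(c^T(TX))$. It also preserves the integral, because localization on $W_-$ gives
\begin{align*}
\int_Y\kappa(\alpha)=\lambda\sum_{h(F)<0}\int_F\frac{\alpha}{e(N)}\qquad\text{for }\deg\alpha=2\dim Y.
\end{align*}

The description of $H_T^*(W_\pm)$ above shows that the rings ${\mc H}_1$ correspond. For $b>1$, the locus $Z_b$ does not meet $X^{ss}$, so $h$ has constant sign on each of its components. The $\mu_b$-fixed locus of $W_\pm$ is the disjoint union of $Y$ and the components of $Z_b$ on which $\pm h>0$. Hence the rings ${\mc H}_b$ correspond too.
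\end{proof}

By Theorem \ref{thm:edge}, the varieties $W_\pm$ and $W_\pm'$ have the same edge kernels. So their graph sums can differ only at vertices that map to $Y$ and $Y'$. We use the fact that the sums are polynomials in $\lambda$ to show that they do not differ.

\subsection{Genus zero}

We argue by induction on the degree of $\beta\in H_2(Y)$. Choose $W=W_\pm$ so that the normal bundle of $Y$ has degree $\ell=\mp p\cdot\beta\geq0$ on $\beta$. Take an invariant of $Y$ whose homogeneous insertions $\kappa(\alpha_i)\psi^{k_i}$ satisfy the dimension constraint. The virtual dimension for $W$ is larger by $\ell+1$. Thus the equivariant invariant of $W$ with insertions $\tilde\alpha_i\psi^{k_i}$ is a polynomial of negative degree, and it vanishes.

In its graph sum, the graph with a single vertex in $Y$ contributes $(\pm\lambda)^{-\ell-1}$ times the given invariant of $Y$. In every other graph, the vertices in $Y$ have degree smaller than that of $\beta$. By induction these other graphs contribute equally for $W$ and $W'$. Hence the invariants of $Y$ and $Y'$ in class $\beta$ agree.

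\subsection{Higher genus}

In genus $g$ the virtual dimensions differ by $\ell+1-g$, which need not be positive for either cut. We make up for this with a shift operator. Let $g\geq1$, and assume that the invariants of $Y$ and $Y'$ agree in genus less than $g$. Put $W=W_-$. By Theorem \ref{thm:general}, $W$ and $W'$ have the same genus zero theory.

Let ${\bf t}(\psi)=\sum t_{ik}\phi_i\psi^k$, where the $\phi_i$ form a basis of $H_T^*(W)$ over ${\mb Q}[\lambda]$ and the $t_{ik}$ are formal variables of the corresponding parity. Let $B={\mb Q}[\lambda][[Q,t]]$. The {\it order} of a monomial in $Q$ and $t$ is the degree of its curve class plus its degree in $t$.

Let ${\mc F}_g$ and ${\mc F}_g'$ be the genus $g$ descendant potentials of $W$ and $W'$; they lie in $B$. Let $\delta$ be the difference of the genus $g$ twisted potentials of $Y$ and $Y'$. The only graphs that may contribute differently to ${\mc F}_g$ and ${\mc F}_g'$ have a vertex of genus $g$ in $Y$, with trees of genus zero attached. Summing over the trees gives
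\begin{align}\label{eq:delta}
{\mc F}_g({\bf t})-{\mc F}'_g({\bf t})=\delta({\bf t}_Y),
\end{align}
where ${\bf t}_Y$ is ${\bf t}|_Y$ plus the contributions of all trees. The series ${\bf t}_Y$ is the same for $W$ and $W'$, and ${\bf t}_Y\equiv{\bf t}|_Y$ modulo $Q$.

For $\alpha\in H_T^*(W)[\psi][[Q,t]]$ put
\begin{align*}
u_\alpha=\alpha(-z)+\sum_{\beta,n}\frac{Q^\beta}{n!}\,ev_{1*}\Big(\frac{ev_2^*\alpha(\psi_2)\prod_{i=3}^{n+2}ev_i^*{\bf t}(\psi_i)}{z-\psi_1}\cap[\ov{\mc M}_{0,n+2}(W,\beta)]^{\rm vir}\Big),
\end{align*}
and let ${\mc T}$ be the set of all $u_\alpha$. In the rest of the proof, $[\,\cdot\,]_+$ denotes the regular part at $z=0$.

In the graph sum for $u_\alpha|_Y$, the graphs whose first marking lies on a vertex contribute principal parts at $z=0$. The others have their first marking at the end of a chain. They are regular at $z=0$, and for $z=-\psi$ the factor $1/(z-\psi_1)$ is the smoothing factor in (\ref{eq:glue}). So the derivative of ${\bf t}_Y$ in the direction $\alpha$ is $[u_\alpha|_Y]_+$ evaluated at $z=-\psi$.

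For $v\in H^*(Y)\otimes R[[z]]$, let $\Theta(v)$ be the derivative of $\delta$ at ${\bf t}_Y$ in the direction $v(-\psi)$. Extend $\Theta$ linearly over $Q$ and $t$. Differentiating (\ref{eq:delta}) gives
\begin{align}\label{eq:poly}
\Theta\big([u|_Y]_+\big)\in B\qquad\text{for all }u\in{\mc T}.
\end{align}
That is, no negative powers of $\lambda$ occur.

We use two known facts. First, ${\mc T}$ is a tangent space of Givental's cone. Hence it is the image of $H_T^*(W)[z][[Q,t]]$ under the fundamental solution at a point $\tau\in H_T^*(W)[[Q,t]]$ \cite{Giv04}. Second, this image is preserved, up to a Novikov monomial, by the shift operator $\Sigma$ of the action (\cite[Theorem 3.14]{Iri17}; see \cite[\S2]{Iri23} for this generality). The operator $\Sigma$ acts separately on the restriction to each fixed component. On $Y$, whose normal bundle has Euler class $p-\lambda$, it can be normalized so that
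\begin{align}\label{eq:shift}
(\Sigma^ku)|_Y(\lambda,z)=\frac{u|_Y(\lambda-kz,z)}{\Pi_k},\qquad\Pi_k=\prod_{c=1}^k(p-\lambda+cz),\qquad k\geq1.
\end{align}
By (\ref{eq:poly}), $\Theta([(\Sigma^ku)|_Y]_+)$ has no negative powers of $\lambda$ for any $u\in{\mc T}$.

\begin{lemma}
$\Theta=0$.
\end{lemma}

\begin{proof}
Write $\Theta=\sum_{\mathsf m}{\mathsf m}\,\Theta_{\mathsf m}$, where ${\mathsf m}$ runs over the monomials in $Q$ and $t$. Each $\Theta_{\mathsf m}$ is an $R$-linear functional that kills all high powers of $z$. Suppose $\Theta\neq0$, and choose ${\mathsf m}$ of least order with $\Theta_{\mathsf m}\neq0$. Let $C$ be the highest power of $\lambda$ that occurs in the values $\Theta_{\mathsf m}(\gamma z^j)$, for $\gamma\in H^*(Y)$ and $j\geq0$. Fix $k>\max(C,0)$.

Given $\gamma$ and $j$, there is $u\in{\mc T}$ with $u|_Y\equiv\gamma z^j$ modulo $(Q,t)$, because $\kappa$ is onto. By (\ref{eq:shift}) and the choice of ${\mathsf m}$, the coefficient of ${\mathsf m}$ in $\Theta([(\Sigma^ku)|_Y]_+)$ is $\Theta_{\mathsf m}(\gamma z^j/\Pi_k)$. So this element is a polynomial in $\lambda$. On the other hand, the expansion of $1/\Pi_k$ in $p$ and $z$ involves only powers $\lambda^{-i}$ with $i\geq k$. So the element has degree at most $C-k<0$, and it vanishes.

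Since $\Pi_k$ is a unit of $H^*(Y)\otimes R[[z]]$, it follows that $\Theta_{\mathsf m}=0$. This is a contradiction.
\end{proof}

The classes $\phi_i|_Y$ span $H^*(Y)$, and ${\bf t}_Y\equiv{\bf t}|_Y$ modulo $Q$. Looking at the terms of lowest degree in $Q$, we conclude from the lemma that $d\delta=0$. Thus the twisted invariants of $Y$ and $Y'$ in genus $g$ with at least one marking agree. Their leading coefficients as $\lambda\to\infty$ are the ordinary invariants, up to a common sign. The invariants without markings then agree by the divisor and dilaton equations. This completes the induction on the genus, and the proof of Theorem \ref{thm:quotient}. \qed

\end{document}
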